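# Odd Torsion of Smooth Proper Threefolds over the Integers

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** We construct smooth proper algebraic spaces $X$ of relative dimension three over $\mathbb Z$ with $H^3(X(\mathbb C),\mathbb Z)\cong\mathbb Z/3\mathbb Z$. The Brauer group of $X$ itself is $\mathbb Z/3\mathbb Z$. It is generated by an Azumaya algebra that is non-trivial on every geometric fibre, including those of characteristics $2$ and $3$. The spaces form an explicit family over $\mathbb Z[t]$ and represent infinitely many isomorphism classes over $\mathbb C$. They are obtained by regluing the total space of a net of plane cubics into a model of its Jacobian fibration. They are not schemes.

**Key words**: everywhere good reduction, Brauer groups, algebraic spaces, genus one fibrations and compactified Jacobians.

**MSC 2020**: Primary 11G35, 14A20, 14D06, 14F22 and 14J30.

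### Contents

§1. Introduction
§2. Preliminaries
§3. Proof of 1.4
§4. Proof of 1.5
§5. On the net over $\mathbb Z[t]$
§6. Proof of 1.6 and complements
References

## §1. Introduction

If $W$ is an algebraic space over a scheme $S$ and $T\to S$ is a morphism, then $W_T$ denotes the base change. Let $\operatorname{Br}(W)$ be the torsion subgroup of $H^2_{\text{ét}}(W,\mathbb G_m)$. For $W$ over $\mathbb C$, the groups $H^i(W,\mathbb Z)$ are the singular cohomology groups of $W(\mathbb C)$. The letter $k$ always denotes an algebraically closed field, of any characteristic.

**1.1. A review of everywhere good reduction over $\mathbb Q$.** The scheme $\operatorname{Spec}\mathbb Z$ has no non-trivial connected finite étale cover, and $\operatorname{Br}(\mathbb Z)=0$. Abrashkin [Ab] and Fontaine [Fo] proved that every smooth proper $\mathbb Z$-scheme $W$ satisfies
$$H^j(W_{\mathbb Q},\Omega^i)=0\qquad\text{for } i\ne j,\quad i+j\le 3 .$$
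Hence $H^3(W_{\mathbb C},\mathbb Z)$ is a finite group, isomorphic to $\operatorname{Br}(W_{\mathbb C})$. Their theorem does not say which finite groups occur.

Over a field, torsion is usually produced by taking general hypersurface sections of a quotient variety. Over $\mathbb Z$ this fails, because the sections acquire primes of bad reduction. It is not even known whether a projective hypersurface of positive dimension and degree at least three can be smooth over $\mathbb Z$ (see [Ch]). This leads to the following questions.

**1.1.1. Questions.** Let $W$ be a smooth proper algebraic space over $\mathbb Z$.

**1)** Can the singular cohomology of $W_{\mathbb C}$ have odd torsion? Can this happen already in degree three?

**2)** Can $W$ carry an Azumaya algebra whose class has odd order greater than one?

We answer these questions affirmatively, with infinitely many examples in relative dimension three. We do not settle their variants in which $W$ is required to be a scheme (see 6.4).

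**1.2. Definitions.** Let $S$ be a noetherian affine scheme.

**1)** A *free net* over $S$ is a triple of cubic forms $F_0,F_1,F_2\in\mathcal O(S)[x,y,z]$ with no common zero in any geometric fibre of $\mathbb P^2_S$. Let $B:=\mathbb P^2_S$ have coordinates $(\mu:\lambda:\nu)$. Put
$$Y:=\{\mu F_0+\lambda F_1+\nu F_2=0\}\subset B\times_S\mathbb P^2_S ,$$
and let $f:Y\to B$ be the first projection.

**2)** A *marking* of a free net is a triple $(\Sigma,U,s)$ as follows:

**(i)** $\Sigma\subset B$ is a closed subscheme, finite over $S$, such that the fibres of $f$ over $B^\circ:=B\setminus\Sigma$ are geometrically integral;

**(ii)** $U\to B$ is a separated étale morphism of finite type such that $U\times_B\Sigma\to\Sigma$ is an isomorphism;

**(iii)** $s$ is a section of $Y_U\to U$ that lies in the smooth locus of this morphism.

The fibres of $f$ over $\Sigma$ may be reducible or non-reduced.

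**1.3. Basic notations.** For a marked free net, let $J\to B^\circ$ be the compactified Jacobian of $Y_{B^\circ}$ in degree zero (see 2.1). Let $h$ be the class of $\mathcal O_B(1)$, or of any of its pull backs. Let $\eta$ be the class on $Y$ of the pull back of $\mathcal O(1)$ from the plane with coordinates $(x:y:z)$.

Our examples come from the following forms over $\mathbb Z[t]$:
$$F_0=x^3+y^3+xyz+y^2z+t\,xy^2,\qquad F_1=z^3+xy^2,\qquad F_2=x^2y. \tag{1}$$

We prove two general theorems and then apply them to (1).

**1.4. Basic Theorem.** *To a marked free net over $S$ one can attach an algebraic space $X$, a proper flat morphism $g:X\to B$ and a section $e$ of $g$, compatibly with base change in $S$. They have the following properties.*

**1)** *We have $X_{B^\circ}=J$ and $X_U\cong Y_U$. The space $X$ is smooth and proper over $S$, with geometrically connected fibres of dimension three.*

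**2)** *There is an Azumaya algebra $\mathcal A$ on $X$ that is non-split over the function field of every geometric fibre of $X\to S$.*

**1.5. Basic Theorem.** *Let $S=\operatorname{Spec}\mathbb C$ in 1.4. Then the groups $H^i(X,\mathbb Z)$, for $i=0,\dots,6$, are*
$$\mathbb Z,\quad 0,\quad \mathbb Zh\oplus\mathbb Z[e],\quad \mathbb Z/3\mathbb Z,\quad \mathbb Z^2\oplus\mathbb Z/3\mathbb Z,\quad 0,\quad \mathbb Z .$$
*Moreover, $\operatorname{Br}(X)\cong\mathbb Z/3\mathbb Z$.*

**1.6. Main Theorem.** *The forms (1) are a free net over $\mathbb Z[t]$, and this net has a marking. For $n\in\mathbb Z$, let $X_n$ be the fibre at $t=n$ of the space given by 1.4. Then $X_n$ is smooth and proper over $\mathbb Z$ of relative dimension three, and the following hold.*

**1)** *We have $H^3(X_{n,\mathbb C},\mathbb Z)\cong\mathbb Z/3\mathbb Z$.*

**2)** *The map $\operatorname{Br}(X_n)\to\operatorname{Br}(X_{n,\mathbb C})$ is an isomorphism of groups of order three. A generator is the class of an Azumaya algebra, and it has order three on every geometric fibre of $X_n\to\operatorname{Spec}\mathbb Z$.*

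**3)** *For each $n$, only finitely many $n'\in\mathbb Z$ satisfy $X_{n',\mathbb C}\cong X_{n,\mathbb C}$.*

**1.7. On contents.** Section 2 states the results we quote. In §3 we glue $J$ to $Y_U$. The resulting space $X$ is isomorphic to $Y$ étale locally on $B$, so it inherits the smoothness of $Y$ in every characteristic.

In §4 we compare the Leray spectral sequences of $f$ and $g$. They have the same second page but differ in one differential, and this produces the torsion. In §5 we determine the reducible members of (1) over every field and construct a marking. Section 6 proves 1.6 and ends with some complements.

**1.8. More on literature.** For surfaces over $\mathbb Z$, see Schröer's theorem that there is no Enriques surface [Sc] and the account of Bernasconi, Martin and Patakfalvi [BMP]. For hypersurfaces, see Chenevier [Ch]. We know of no earlier smooth proper scheme or algebraic space over $\mathbb Z$ with odd torsion in its singular cohomology or in its Brauer group.

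The underlying geometry over $\mathbb C$ is not new. Torsion in $H^3$ of unirational threefolds goes back to Artin and Mumford [ArM]. Dolgachev and Gross [DG] relate genus one fibrations to the Brauer groups of their Jacobians. Căldăraru [Ca] constructs twisted universal sheaves on analytic small resolutions of Jacobian threefolds, and §3 is a version of that idea over an arbitrary base. For small resolutions whose exceptional curves are torsion, see also [KKSS].

The new ingredient is arithmetic: the net (1) is free and admits a marking at all primes simultaneously.

## §2. Preliminaries

In 2.1 we recall compactified Jacobians, in 2.2 some facts on algebraic spaces, and in 2.3 the geometry of a free net.

**2.1. Compactified Jacobians.** Let $C\to T$ be a flat projective family of geometrically integral plane cubics over a noetherian scheme. Consider the functor of flat families of rank one torsion-free sheaves of Euler characteristic $d$ on its fibres, modulo line bundles from the base, and sheafify it for the étale topology. We use three results of Altman and Kleiman [AK, §5 and §8, in particular (8.8)].

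**(a)** This functor is represented by a proper $T$-scheme $J^d$.

**(b)** The morphism $C\to J^{-1}$ that takes a point $c$ to its ideal sheaf $I_c$ is an isomorphism.

**(c)** The only endomorphisms of such a flat family of sheaves are the multiplications by functions on its base.

Put $J:=J^0$. By (b), a section $s$ in the smooth locus of $C\to T$ gives an isomorphism
$$\theta_s:C\xrightarrow{\ \sim\ }J,\qquad c\mapsto I_c\otimes\mathcal O(s).$$
It takes $s$ to the zero section. If $s'$ is a second such section, then $\theta_{s'}\theta_s^{-1}$ is tensorization by $\mathcal O(s'-s)$. On a geometric fibre, this automorphism comes from the action of the connected algebraic group $\operatorname{Pic}^0$ of the curve.

**2.2. Algebraic spaces.** We use the following facts.

**(a)** Descent data for algebraic spaces along a finite family of jointly surjective étale morphisms are effective [St, Tag 0ADV].

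**(b)** The complex points of a smooth proper algebraic space over $\mathbb C$ form a compact complex manifold [Ar, §7]. Its étale and singular cohomology with finite coefficients agree, by étale descent from the case of schemes.

**(c)** If $W$ is a regular noetherian algebraic space and $W'$ is a dense open subspace, then $\operatorname{Br}(W)\to\operatorname{Br}(W')$ is injective [AnM, Prop. 2.5]. By passage to the limit, $\operatorname{Br}(W)\to\operatorname{Br}(W_{\mathbb Q})$ is injective when $W$ is smooth and proper over $\mathbb Z$.

**2.3. Lemma.** *For a free net over $S$, the following hold.*

**1)** *The morphism $f$ is flat, and $Y$ is smooth and projective over $S$.*

**2)** *If $S=\operatorname{Spec}k$, then the generic fibre of $f$ has no rational point.*

**3)** *If $S=\operatorname{Spec}\mathbb C$, then $Y$ has no odd cohomology and $H^2(Y,\mathbb Z)=\mathbb Zh\oplus\mathbb Z\eta$.*

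*Proof:* Two plane cubics always meet. So $F_0,F_1,F_2$ are linearly independent in every geometric fibre, and $f$ is flat.

The three forms define a surjection $\mathcal O^3\to\mathcal O(3)$ on $\mathbb P^2_S$. The scheme $Y$ is the $\mathbb P^1$-bundle of lines in its kernel, with tautological class $h$. This gives 1) and 3).

Over $k$ it also gives $\operatorname{Pic}(Y)=\mathbb Zh\oplus\mathbb Z\eta$. These two classes have degrees $0$ and $3$ on the generic fibre of $f$. The closure of a rational point would be a divisor of degree $1$ on that fibre, so 2) holds. ∎

## §3. Proof of 1.4

We construct $X$ in 3.1 and $\mathcal A$ in 3.2. In 3.3 we show that $\mathcal A$ is non-split.

**3.1. The gluing.** The morphisms $B^\circ\to B$ and $U\to B$ form an étale covering. As $U\to B$ is separated and étale, its diagonal is open and closed in $U\times_BU$. Let $V$ be the complement of the diagonal. By 1.2 2) (ii), $V$ lies over $B^\circ$.

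Take $J$ over $B^\circ$ and $Y_U$ over $U$, and define the transition isomorphisms as follows.

- Over $U\times_BB^\circ$ use $\theta_s$.
- Over the diagonal of $U\times_BU$ use the identity.
- Over $V$ use $\theta_{s_2}^{-1}\theta_{s_1}$, where $s_1,s_2$ are the two pull backs of $s$.

Over $B^\circ$, all these maps come from identifications with the single scheme $J$, so the cocycle condition holds there. Every remaining point of a triple overlap lies in the open diagonal of $U\times_BU\times_BU$, where all the maps are identities. By 2.2 (a) we obtain an algebraic space $g:X\to B$. The zero section of $J$ and the section $s$ glue to a section $e$ in the smooth locus of $g$. The construction commutes with base change in $S$.

The smooth locus of $f$ surjects onto $B^\circ$, so it has sections étale locally there. Hence $X$ and $Y$ are isomorphic étale locally on all of $B$. It follows that $g$ is proper and flat with geometrically connected fibres. By 2.3 1), the space $X$ is smooth over $S$ of relative dimension three. This proves 1.4 1).

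**3.2. The algebra.** Choose a finite étale covering family $(T_i\to B)$ of finite type, with sections $s_i$ in the smooth loci of $Y_{T_i}\to T_i$. Here "finite" refers to the index set. We take $(T_0,s_0)=(U,s)$, and we take every other $T_i$ to lie over $B^\circ$. By 3.1 the section $s_i$ identifies $X_{T_i}$ with $Y_{T_i}$.

On $X_{T_i}\times_{T_i}Y_{T_i}$ put
$$\mathcal F_i:=I_\Delta\otimes\operatorname{pr}_2^*\mathcal O(s_i),$$
where $I_\Delta$ is the ideal of the diagonal. This sheaf is flat over $X_{T_i}$. Fix $m$ large enough that each
$$\mathcal E_i:=\operatorname{pr}_{1*}\bigl(\mathcal F_i\otimes\operatorname{pr}_2^*\mathcal O(m\eta)\bigr)$$
is locally free of rank $3m$ and commutes with base change.

Over $B^\circ$, each $\mathcal F_i$ is a universal sheaf for $J$. So on an overlap lying over $B^\circ$, the two sheaves are isomorphic étale locally on $X$. By 2.1 (c), such an isomorphism is unique up to a unit. It therefore induces a canonical isomorphism between the algebras $\mathcal End(\mathcal E_i)$.

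On the diagonal of $U\times_BU$ we use the identity. The cocycle condition follows from the uniqueness just noted. So the algebras $\mathcal End(\mathcal E_i)$ descend to an Azumaya algebra $\mathcal A$ on $X$.

**3.3. End of the proof of 1.4.** We may assume that $S=\operatorname{Spec}k$. Put $K:=k(B)$. Let $C$ be the generic fibre of $f$, and let $E$ be that of $g$. We do not assume that $C$ is smooth.

The bundle of lines in $\mathcal E_i$ parametrizes non-zero sections up to scalars. So over the open subset $\operatorname{Pic}^0_C\subset E$, the Severi–Brauer scheme of $\mathcal A$ parametrizes the effective divisors in the linear systems $|L\otimes\mathcal O(m\eta)|$, for $L\in\operatorname{Pic}^0_C$.

Suppose that $\mathcal A$ splits over $K(E)$. The curve $E$ is regular, because $X$ is. So $\mathcal A$ is Brauer trivial on $E$. The gerbe of universal sheaves on $E\times_KC$ has the same class as $\mathcal A$, up to sign, by the construction in 3.2. Hence there is a universal sheaf $\mathcal F$ on $E\times_KC$.

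Let $K'/K$ be a finite separable extension over which $C$ has a smooth point $c_0$. Identify $C_{K'}$ with $E_{K'}$ by $\theta_{c_0}$. Then
$$\mathcal F_{K'}\cong I_\Delta\otimes\operatorname{pr}_2^*\mathcal O(c_0)\otimes\operatorname{pr}_1^*M$$
for a line bundle $M$ on $E_{K'}$. This formula shows that $\mathcal F$ is also a flat family, parametrized by $C$, of rank one torsion-free sheaves on $E$. Their Euler characteristic is $d:=\deg M-1$.

The curve $E$ is a plane cubic, embedded by $3e$. So $\mathcal F$ defines a morphism $C\to J^d_E$, where $J^d_E$ is as in 2.1. The displayed formula and 2.1 (b) show that this morphism is an isomorphism over $K'$, hence over $K$. But $J^d_E$ has the rational point $\mathcal O(de)$. This contradicts 2.3 2), and 1.4 2) follows. ∎

## §4. Proof of 1.5

In this section $S=\operatorname{Spec}\mathbb C$ and we use the classical topology. The set $\Sigma$ is finite. We identify the direct image sheaves of $f$ and $g$ in 4.1, and we compare the two spectral sequences in 4.2 and 4.3.

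**4.1. The direct images.** Choose small disjoint balls around the points of $\Sigma$. Each ball lifts to $U$ through the point above its centre. So 3.1 identifies $X$ with $Y$ over these balls. Over small open subsets of $B^\circ$, we identify $X$ with $Y$ by means of local sections and the maps $\theta$.

All overlaps of distinct sets of this covering lie in $B^\circ$. By 2.1, on each fibre over an overlap the two identifications differ by an element of a connected group. They therefore induce the same map on the cohomology of that fibre. By proper base change, they glue to identifications
$$\mathcal H^q:=R^qf_*\mathbb Z=R^qg_*\mathbb Z .$$

We have $\mathcal H^0=\mathbb Z$, and $\mathcal H^q=0$ for $q>2$. The fibres over $B^\circ$ are integral, so the degree identifies $\mathcal H^2|_{B^\circ}$ with $\mathbb Z$. Let $j:B^\circ\to B$ be the inclusion. By adjunction we obtain
$$\deg:\mathcal H^2\to j_*\mathbb Z=\mathbb Z .$$
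Its kernel $\mathcal K$ is supported on $\Sigma$. The class $[e]\in H^2(X,\mathbb Z)$ gives a global section of $\mathcal H^2$ of degree one. Hence $\mathcal H^2=\mathbb Z[e]\oplus\mathcal K$, and in particular
$$H^1(B,\mathcal H^2)=0. \tag{2}$$

Put
$$M:=H^0(B,\mathcal H^2),\qquad M_0:=H^0(B,\mathcal K),\qquad N:=H^2(B,\mathcal H^1).$$
Then $M=\mathbb Z[e]\oplus M_0$ and $M_0=H^0_\Sigma(B,\mathcal H^2)$.

**4.2. The two spectral sequences.** Let $W$ be $X$ or $Y$. The second page of the Leray spectral sequence of $W\to B$ is $H^p(B,\mathcal H^q)$ in both cases. Write
$$d_W:M\to N$$
for its differential $d_2^{0,2}$.

The map $H^*(B,\mathbb Z)\to H^*(W,\mathbb Z)$ is injective. For $X$ this follows from the section $e$. For $Y$ it follows from $f_*(\eta\cdot f^*c)=3c$, as $H^*(B,\mathbb Z)$ is torsion-free. So every differential into the bottom row vanishes. Using (2) and the vanishing of the odd cohomology of $B$, we get:

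**(a)** $H^1(W,\mathbb Z)=H^0(B,\mathcal H^1)$;

**(b)** $H^2(W,\mathbb Z)$ has a filtration with successive quotients $\mathbb Zh$, $H^1(B,\mathcal H^1)$ and $\operatorname{Ker}(d_W)$;

**(c)** $H^3(W,\mathbb Z)=\operatorname{Coker}(d_W)$.

Apply this to $Y$, using 2.3 3). The image of $\eta$ in $M$ has degree three, so the kernel of $H^2(Y,\mathbb Z)\to M$ is $\mathbb Zh$. We conclude that
$$H^0(B,\mathcal H^1)=H^1(B,\mathcal H^1)=0,\qquad d_Y:M/\mathbb Z\eta\xrightarrow{\ \sim\ }N. \tag{3}$$

**4.3. Key Lemma.** *The maps $d_X$ and $d_Y$ agree on $M_0$, and $d_X([e])=0$.*

*Proof:* The second assertion holds because $[e]$ comes from $H^2(X,\mathbb Z)$.

For the first, consider the Leray spectral sequence with supports in $\Sigma$. It maps to the ordinary one. So the restriction of $d_W$ to $M_0$ is the composite
$$H^0_\Sigma(B,\mathcal H^2)\xrightarrow{\ d_2\ }H^2_\Sigma(B,\mathcal H^1)\longrightarrow H^2(B,\mathcal H^1).$$
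The second arrow depends only on the sheaf $\mathcal H^1$. By excision, the first arrow depends only on the restriction of $W\to B$ to the balls of 4.1. Over these balls $X$ and $Y$ are isomorphic, by the isomorphisms that were used to identify the sheaves $\mathcal H^q$. ∎

**4.4. End of the proof of 1.5.** By 4.2 (c), 4.3 and (3),
$$H^3(X,\mathbb Z)=N/d_Y(M_0)\cong M/(M_0+\mathbb Z\eta).$$
The degree identifies the last group with $\mathbb Z/3\mathbb Z$.

Since $M_0\cap\mathbb Z\eta=0$, we also get $\operatorname{Ker}(d_X)=\mathbb Z[e]$. So 4.2 (a), (b) and (3) give
$$H^1(X,\mathbb Z)=0,\qquad H^2(X,\mathbb Z)=\mathbb Zh\oplus\mathbb Z[e].$$
The groups in degrees $4$, $5$ and $6$ follow from Poincaré duality and the universal coefficient theorem.

The classes $h$ and $[e]$ are divisor classes. So for each $r\ge1$, the Kummer sequence gives
$$\operatorname{Br}(X)[r]\cong\operatorname{Coker}\bigl(H^2(X,\mathbb Z)\to H^2(X,\mathbb Z/r\mathbb Z)\bigr)\cong H^3(X,\mathbb Z)[r].$$
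Hence $\operatorname{Br}(X)\cong\mathbb Z/3\mathbb Z$. ∎

## §5. On the net over $\mathbb Z[t]$

In this section $S=\operatorname{Spec}\mathbb Z[t]$ and the forms are those of (1). In 5.1 and 5.2 we check freeness and exclude unions of three lines. In 5.3 and 5.4 we find all reducible members. In 5.5 we construct the marking.

The member of the net at $(1:\lambda:\nu)$ is
$$F=\lambda z^3+qz+c, \tag{4}$$
where
$$q:=y(x+y),\qquad c:=x^3+\nu x^2y+(\lambda+t)xy^2+y^3 .$$

**5.1. Lemma.** *The net (1) is free. Over any $k$, its only reducible member with $\mu=0$ is $x^2y$.*

*Proof:* At a common zero, $F_2=0$ gives $xy=0$. Then $F_1=0$ gives $z=0$, and $F_0=0$ gives $x^3+y^3=0$. So $x=y=z=0$.

Any other member with $\mu=0$ is proportional to $z^3+xy(y+\nu x)$. This is an Eisenstein polynomial in $z$ at the prime $x$ of $k[x,y]$. ∎

**5.2. Key Proposition.** *For all $t,\lambda,\nu\in k$, the form (4) is not a product of three linear forms.*

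*Proof:* Suppose that it is.

If $\lambda=0$, then $F$ has degree one in $z$, so two of the factors do not involve $z$. Their product divides both $q$ and $c$. Thus $q$ divides $c$, which is false because $y$ does not divide $c$.

So $\lambda\neq0$. We can write $F=\lambda\prod_{i=1}^3(z-m_i)$, with linear forms $m_i\in k[x,y]$ whose sum is zero.

**Case 1: $k$ has characteristic $3$.** Comparing coefficients of $z$ gives
$$q=-\lambda(m_1^2+m_1m_2+m_2^2)=-\lambda(m_1-m_2)^2 .$$
This is impossible, as $q$ has two distinct zeros.

**Case 2: $k$ has characteristic different from $3$.** Let $\omega\in k$ be a primitive cube root of unity. There are linear forms $u,v$ with $m_i=\omega^iu+\omega^{2i}v$. Then
$$F=\lambda\bigl(z^3-3uvz-u^3-v^3\bigr).$$
So $-3\lambda uv=y(x+y)$. After exchanging $u$ and $v$ if necessary, we have $u=\alpha y$ and $v=\beta(x+y)$ with $\alpha\beta\ne0$. The coefficients of $x^3$ and $y^3$ in $c=-\lambda(u^3+v^3)$ give
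$$-\lambda\beta^3=1=-\lambda(\alpha^3+\beta^3).$$
Hence $\alpha=0$, a contradiction. ∎

**5.3. Three families of reducible members.** Put
$$P:=(w^3-1)^3\bigl(w^4-2w^3+(t-1)w-1\bigr)-w^4,\qquad R:=\mathbb Z[t,w]/(P).$$
The polynomial $P$ is monic of degree $13$ in $w$, so $R$ is finite over $\mathbb Z[t]$. Its constant term is $1$, so $w$ is a unit of $R$. The relation $P=0$ then shows that $w^3-1$ is a unit. Thus
$$a:=\frac{w^3-1}{w}\in R^\times .$$
Wherever $w$ and $w^3-1$ are invertible, the equation $P=0$ is equivalent to
$$t=3w^2-a(1+w)+a^{-3}=-w^3+2w^2+1+\frac1w+\frac{w^3}{(w^3-1)^3}. \tag{5}$$

Let $\Sigma_0$ and $\Sigma_1$ be the sections $(0:0:1)$ and $(1:0:t)$ of $B\to S$. Let
$$\iota:\operatorname{Spec}R\to B,\qquad(\mu:\lambda:\nu)=(1:-a^{-3}:3w-a).$$

**5.4. Proposition.** *The morphism $\iota$ is a closed embedding. Its image $\Sigma_2$ and the sections $\Sigma_0,\Sigma_1$ are pairwise disjoint. Their union $\Sigma$ is exactly the locus where the fibre of $f$ is not geometrically integral.*

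*Proof:* On $\Sigma_2$ both $\mu$ and $\lambda$ are units, which gives the disjointness. A cubic is not integral exactly when it has a linear factor. By 5.1, it remains to study the linear factors of (4) over $k$.

A factor that does not involve $z$ must divide $\lambda$, $q$ and $c$. So $\lambda=0$ and the factor is $x+y$. When $\lambda=0$ we have $c(-1,1)=\nu-t$. So such a factor exists exactly on $\Sigma_1$.

A form $z-m$, with $m\in k[x,y]$ linear, divides $F$ exactly when $c=-\lambda m^3-mq$. Let $a$ be the coefficient of $x$ in $m$. The coefficient of $x^3$ gives $\lambda a^3=-1$. So $a\neq0$ and we can write $m=a(x+wy)$. The condition becomes
$$c=(x+wy)^3-a(x+wy)\,y(x+y).$$
Comparing the other three coefficients gives
$$\nu=3w-a,\qquad\lambda+t=3w^2-a(1+w),\qquad 1=w^3-aw .$$
By (5), these equations say precisely that $(t,w)$ is a $k$-point of $\operatorname{Spec}R$ with image $(1:\lambda:\nu)$. The same computation gives, over $R$, the identity
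$$F=(z-m)\,Q,\qquad m=a(x+wy),\qquad Q=\lambda(z^2+zm+m^2)+q . \tag{6}$$

The morphism $\iota$ is finite. To prove that it is a closed embedding, it suffices to check injectivity on $k$-points and on $k[\varepsilon]$-points for every $k$, where $\varepsilon^2=0$.

By 5.2, the conic $Q$ is irreducible at every $k$-point. So $F$ determines $m$, and hence $w$.

Now take two $k[\varepsilon]$-points with the same image. They give two factorizations
$$(z-m)Q=(z-m-\varepsilon m')(Q+\varepsilon Q'),$$
with $m'\in k[x,y]$. Thus $m'Q=(z-m)Q'$ modulo $\varepsilon$. As $Q$ is irreducible modulo $\varepsilon$, the form $z-m$ divides $m'$ there. Hence $m'=0$, and the two points coincide. ∎

**5.5. Corollary.** *The net (1) has a marking with the subscheme $\Sigma$ of 5.4.*

*Proof:* For each $i$ we give a coordinate line $\ell_i$ and a point $\sigma_i$ of $\ell_i$, defined over $\Sigma_i$. In every geometric fibre, $\sigma_i$ is a simple zero of the restriction of the cubic to $\ell_i$.

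| $i$ | $\ell_i$ | restriction of the cubic | $\sigma_i$ |
|---|---|---|---|
| $0$ | $z=0$ | $x^2y$ | $(1:0:0)$ |
| $1$ | $x=0$ | $y^2(y+z)$ | $(0:1:-1)$ |
| $2$ | $z=0$ | $-m(\lambda m^2+q)$ | $(w:-1:0)$ |

The last row comes from (6). At $\sigma_2$ we have $m=0$ and $q=1-w$. The element $1-w$ is a unit of $R$, because it divides $w^3-1$. So this zero is simple.

Let $V_i$ be the open subscheme of $Y\cap(B\times_S\ell_i)$ on which the projection to $B$ is étale. Its points are the simple zeros on $\ell_i$, and they are smooth points of the fibres of $f$. The point $\sigma_i$ is a section of the separated étale morphism $V_i\to B$ over $\Sigma_i$. So its image is open and closed in $V_i\times_B\Sigma$.

Remove the rest of $V_i\times_B\Sigma$ from $V_i$, and call the result $U_i$. Put $U:=U_0\sqcup U_1\sqcup U_2$, and let $s$ be given by the inclusions $U_i\subset Y$. Then $(\Sigma,U,s)$ is a marking. ∎

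## §6. Proof of 1.6 and complements

By 5.1, 5.5 and 1.4, we obtain a smooth proper algebraic space over $\mathbb Z[t]$. Its fibres $X_n$ are smooth and proper over $\mathbb Z$. Part 1) of 1.6 follows from 1.5. We prove part 2) in 6.1, and part 3) in 6.2 and 6.3.

**6.1. Step 1: the Brauer group.** Write $X:=X_n$. By 1.5, the group $\operatorname{Br}(X_{\mathbb C})$ has order three. By 1.4 2), it is generated by the class of $\mathcal A$. So $\operatorname{Br}(X)\to\operatorname{Br}(X_{\mathbb C})$ is surjective.

Let $\beta\in\operatorname{Br}(X)[r]$ lie in the kernel. Lift $\beta_{\mathbb Q}$ to a class $\gamma\in H^2(X_{\mathbb Q},\mu_r)$. Over $\mathbb C$, the class $\gamma$ is the Chern class of a line bundle. By 1.5 it is an integral combination of $h$ and $[e]$. Both of these come from line bundles on $X$. After subtracting this combination, we may assume that $\gamma$ vanishes over $\mathbb C$, and hence over $\overline{\mathbb Q}$.

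By 1.5 we have $H^1(X_{\overline{\mathbb Q}},\mu_r)=0$. The Hochschild–Serre spectral sequence now shows that $\beta_{\mathbb Q}$ is the pull back of a class $\beta_0\in\operatorname{Br}(\mathbb Q)$.

The section $e$ provides a $\mathbb Z$-point of $X$. Restricting $\beta$ to this point shows that $\beta_0$ comes from $\operatorname{Br}(\mathbb Z)=0$. Thus $\beta_{\mathbb Q}=0$, and $\beta=0$ by 2.2 (c).

So $\operatorname{Br}(X)$ has order three and is generated by the class of $\mathcal A$. By 1.4 2), this class is non-zero on every geometric fibre. This proves 1.6 2).

**6.2. Step 2: an invariant.** In this step we work over $\mathbb C$, with $X:=X_{n,\mathbb C}$.

By adjunction, $\omega_{Y/B}=f^*\mathcal O_B(1)$. Hence $R^1f_*\mathcal O_Y=\mathcal O_B(-1)$. Since $X$ and $Y$ are isomorphic étale locally on $B$, we have $g_*\mathcal O_X=\mathcal O_B$, the sheaf $g_*\omega_{X/B}$ is invertible, and $g^*g_*\omega_{X/B}\to\omega_{X/B}$ is an isomorphism.

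Over $B^\circ$, the normal bundle of $e$ is the Lie algebra $R^1f_*\mathcal O_Y$ of the relative Picard scheme. As $\Sigma$ has codimension two, it follows that $e^*\omega_{X/B}=\mathcal O_B(1)$. Therefore
$$\omega_X=g^*\mathcal O_B(-2).$$
So $g$ is the morphism from $X$ to the Proj of its anticanonical ring. Every isomorphism $X_{n,\mathbb C}\cong X_{n',\mathbb C}$ thus covers an automorphism of $B$.

The fibres of $g$ are isomorphic to those of $f$. So this automorphism of $B$ matches the two sets $\Sigma$. By 5.1 and 5.2, the point $(0:0:1)$ is the only one with a non-reduced fibre, so it is fixed.

Project the other points of $\Sigma$ from $(0:0:1)$, using the coordinate $\lambda/\mu$. By 5.4 we obtain the finite set
$$\Lambda_n:=\{0\}\cup\Bigl\{-\frac{w^3}{(w^3-1)^3}\ :\ P(n,w)=0\Bigr\}\subset\mathbb P^1(\mathbb C).$$
We have shown that its $\operatorname{PGL}_2(\mathbb C)$-orbit depends only on the isomorphism class of $X_{n,\mathbb C}$. The same is then true of the finite set of cross-ratios of its quadruples of distinct points.

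**6.3. Step 3: end of the proof of 1.6.** The right hand side of (5) has poles at $w=0$, $w=\infty$ and $w=1$. So as $|n|\to\infty$, the equation $P(n,w)=0$ has solutions tending to each of these three points. Let $\lambda_0,\lambda_\infty,\lambda_1\in\Lambda_n$ be the corresponding elements.

Near these three points, (5) gives $n\sim w^{-1}$, $n\sim-w^3$ and $n\sim w^3/(w^3-1)^3$, respectively. Hence
$$\lambda_0\sim n^{-3},\qquad\lambda_\infty\sim-n^{-2},\qquad\lambda_1\sim-n .$$
For large $|n|$, the points $0,\lambda_0,\lambda_\infty,\lambda_1$ are therefore distinct. One of their cross-ratios is
$$\frac{\lambda_0(\lambda_1-\lambda_\infty)}{\lambda_\infty(\lambda_1-\lambda_0)}\sim-\frac1n .$$
This number is non-zero and tends to zero. So it lies in a given finite set for only finitely many $n$. Together with 6.2, this proves 1.6 3). ∎

**6.4. Complements. 1)** The spaces $X_n$ are not schemes. In the fibre $x^2y=0$ of $X_{n,\mathbb C}$, the line $\Gamma=\{x=0\}$ is disjoint from $e$. So $h\cdot\Gamma=[e]\cdot\Gamma=0$, and by 1.5 every divisor has degree zero on $\Gamma$. On a smooth proper scheme, the complement of an affine open subset meeting $\Gamma$ would be a divisor of positive degree on $\Gamma$.

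**2)** The geometric fibres of $X_n$ are unirational. Indeed, $Y_k$ is rational by the proof of 2.3, and the rule $y\mapsto\mathcal O(3y-\eta)$ defines a rational map $Y_k\dashrightarrow X_{n,k}$. This map is dominant whenever multiplication by $3$ is surjective on the Jacobian of the generic fibre. That holds if $k$ has characteristic different from $3$. In characteristic $3$ it holds because the Jacobian is not additive: the integral members of (4) with $\lambda=0$ have an ordinary node at $(0:0:1)$, so the generic member is not cuspidal.

**3)** For every $r\ge1$, the Brauer group of the $r$-fold product $X_n^r$ over $\mathbb Z$ contains $(\mathbb Z/3\mathbb Z)^r$, and this subgroup injects into $\operatorname{Br}(X^r_{n,\mathbb C})$. To see this, pull back $\mathcal A$ along the $r$ projections and restrict to the factors through a $\mathbb Z$-point.
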